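\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bw}{\mathbf w}
\newcommand{\Knum}{K_{\mathrm{num}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
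\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Com}{Com}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Fl}{Fl}

\title[An Area Bound for DT Invariants]{An Area Bound for Donaldson--Thomas Invariants of Compact Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective Calabi--Yau threefold, and take a Bridgeland stability condition with central charge $Z$ in the distinguished component of its stability manifold. We show that the generalized Donaldson--Thomas invariant of every class $\gamma$ has absolute value at most $\exp(C|Z(\gamma)|^2)$. This is the upper bound predicted by the Bekenstein--Hawking area law. It holds in all ranks and in the presence of strictly semistable objects, and $C$ is locally uniform in the stability condition.

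Semistable objects of mass $M$ are presented as complexes of matrices with $O(M^2)$ entries. Wall-crossing and a cluster expansion turn their invariant into a sum of Behrend weighted Euler characteristics of intersections of quadrics in $O(M^2)$ variables. These are estimated by bounding the degrees of a normal cone and of the conormal varieties of its components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the rate at which the Donaldson--Thomas invariants of a compact Calabi--Yau threefold grow with the charge. Our main result is the following.

\begin{theorem}\label{thmmain}
Let $X$ be a smooth projective Calabi--Yau threefold and let $\sigma=(Z,\cP)\in\Stab^\dagger(X)$. There is a constant $C$ so that the generalized Donaldson--Thomas invariants and the BPS indices satisfy
\begin{equation}\label{eqnmain}
|\DT_\sigma(\gamma)|\leq \exp\big(C|Z(\gamma)|^2\big),\qquad |\Omega_\sigma(\gamma)|\leq \exp\big(C|Z(\gamma)|^2\big)
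\end{equation}
for every nonzero $\gamma\in\Knum(X)$, and both vanish unless $\|\gamma\|\leq C|Z(\gamma)|$. One constant works for all stability conditions in a neighborhood of $\sigma$.
\end{theorem}

Here $\Stab^\dagger(X)$ consists of the numerical stability conditions that can be deformed to one of those constructed by Li \cite{Li}. It is non-empty for every $X$ and contains the distinguished components of \cite{LLL}. Definitions are recalled in Section \ref{secnotation}. The vanishing statement is the support property, and the new assertion is \eqref{eqnmain}.

In string theory $\Omega_\sigma(\gamma)$ counts BPS states of charge $\gamma$ and mass proportional to $|Z(\gamma)|$. The horizon area of a black hole is at most a multiple of the square of its mass, so the Bekenstein--Hawking formula suggests \eqref{eqnmain}. Kontsevich and Soibelman \cite[Section 3.9]{KSanalytic} record growth like $e^{c\|\gamma\|^2}$ as a prediction of the conjecture of Ooguri, Strominger and Vafa \cite{OSV}, in contrast with the exponential growth expected for local threefolds. The same rate is assumed by Pioline and Vandoren \cite{PV} in their treatment of D-instanton sums. There are numerical studies for curve counting invariants \cite{HKMT,AKP}, but we know of no earlier theorem giving a rate of growth for all classes on a general compact threefold. The exponent $2$ is not obvious even physically. Denef and Moore \cite{DM} found bound states of charge $\Lambda\gamma$ with entropy of order $\Lambda^3$, at K\"ahler moduli which grow with $\Lambda$. Theorem \ref{thmmain} shows that the index cannot grow like this while $\sigma$ stays in a compact subset of $\Stab^\dagger(X)$.

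We prove only the upper half of the prediction. We give no lower bound, and our constant is not the one predicted by supergravity. The theorem does give the following Gaussian analogue of the convergence of a Borel transform.

\begin{corollary}
For $C$ as above, the series
\[
\sum_{\gamma\neq 0}\Omega_\sigma(\gamma)\exp\big(-t|Z(\gamma)|^2+\vartheta(\gamma)\big)
\]
converges absolutely to a holomorphic function of $(t,\vartheta)\in\{\operatorname{Re}t>C\}\times\Hom(\Knum(X),\bC)$.
\end{corollary}
\begin{proof}
Each term is at most $\exp\big(-(\operatorname{Re}t-C)C^{-2}\|\gamma\|^2+\|\vartheta\|\,\|\gamma\|\big)$ in absolute value. These bounds are summable over the lattice, locally uniformly in $(t,\vartheta)$.
\end{proof}

Let us outline the proof of Theorem \ref{thmmain}. Semistable objects of mass $M$ can be represented by complexes of $O(M)$ projective modules over a fixed finite dimensional algebra (Sections \ref{secmodels} and \ref{secsemistable}). The scheme of such complexes is cut out by $O(M^2)$ quadrics in $O(M^2)$ variables. So we need estimates that are exponential in the number of variables. A factorial estimate would put an extra logarithm in the exponent. There are three things to control: the Behrend function, the semistability condition, and the strictly semistable objects.

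The Behrend function is defined by a normal cone. Consider the scheme $R=\{x_1^2=\cdots=x_N^2=0\}$. Its Behrend function has the value $2^N$, which is the multiplicity of its normal cone. This cone is the limit as $t\to0$ of the graphs $\{x_i^2=ty_i\}$, which have degree $2^N$. In general the degree of the graph bounds the total multiplicity of the cone, because the hyperplane class is non-negative on every component of the limit. This positivity is classical \cite[Chapter 12]{Ful}, and McLean \cite[Section 6]{McL} uses deformation to the normal cone in this way to bound Gromov--Witten invariants. In Section \ref{secbehrend} we apply it to the graphs and also to their conormal bundles. Combined with Milnor's method \cite{Mil} for bounding Betti numbers, it gives an exponential bound for Behrend weighted Euler characteristics.

We know of no description of Bridgeland semistability by equations of bounded degree. Instead we write the indicator function of the semistable locus as a signed sum of Euler characteristics of fibers of intersections of quadrics. The size of such an expression is its \emph{complexity} (Section \ref{seccomplexity}). Inverting the Harder--Narasimhan recursion, as in \cite{Rei,Joy}, shows that a quadratic bound on complexity survives deformation of the stability condition. We then pass from modules over an algebra to $(\bP^1)^n$ and from there to $X$. This is the route by which \cite{LLL} establish the mass-Hom bounds of \cite{HLR}.

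When there are strictly semistable objects, $\DT_\sigma(\gamma)$ is a residue of a sum whose terms have poles of high order. In Section \ref{seccluster} we cancel the poles explicitly by a cluster expansion, leaving only Euler characteristics. The estimates are assembled in Section \ref{secmain}. The Calabi--Yau condition is never used, so the numbers \eqref{eqndt} satisfy the same bound on any smooth projective variety.

\section{Notation and Conventions}\label{secnotation}

We work over $\bC$, and $X$ is a smooth projective variety. Its numerical Grothendieck group $\Knum(X)$ carries a fixed norm. Constants in $O(\cdot)$ may depend on $X$ and on the fixed algebras, functors and stability conditions under discussion. They never depend on the object, class, phase or filtration being estimated.

We write $\int\alpha\,d\chi$ for the integral of a constructible function against the Euler characteristic. The quotient of a constructible set by a constructible equivalence relation is again a constructible set \cite{Poi}. We use Fubini's theorem for constructible maps between such sets. The degree of an affine variety is that of its projective closure, and it does not increase under linear projections. By \emph{B\'ezout's inequality} we mean that the degrees of the irreducible components of $Y\cap\{f_1=\cdots=f_r=0\}$ sum to at most $\deg Y\prod\deg f_i$ for non-constant polynomials $f_i$ \cite[Section 8.4]{Ful}.

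An \emph{algebra} $A$ is basic, finite dimensional and of finite global dimension. If $V$ is a finitely generated graded projective $A$-module, then $|V|$ is its number of indecomposable summands. The subscheme
\[
\Com(V)=\{d : d^2=0\}\subset\End^1(V)
\]
is cut out by $O(|V|^2)$ quadrics in an affine space of dimension $O(|V|^2)$. A differential is \emph{minimal} if its entries lie in the radical. Each $P\in D^b(A)$ is represented by a minimal complex $(V,d)$, unique up to isomorphism, and we put $|P|=|V|$. This number is subadditive in triangles, so $|P|=O(\dim H^*(P))$.

Stability conditions are numerical. We give them Bridgeland's metric \cite[Section 8]{Bri}, which is the supremum over nonzero objects of the differences of $\phi^+$, of $\phi^-$ and of the logarithm of the mass $m_\sigma$. Let $\Sigma$ be an elliptic curve and put $\Pi=(\bP^1)^n$. Let $g:\Sigma^n\to\Pi$ and $s:\Pi\to\bP^n$ be the quotients by $\{\pm1\}^n$ and by the symmetric group. Let $H$ be the sum of the pullbacks to $\Sigma^n$ of the class of a point.

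\begin{theorem}[{\cite{Li}, \cite[Sections 4--6]{LLL}}]\label{thmli}\hfill
\begin{enumerate}
\item There is a continuous family of stability conditions $\sigma^{a,b}_{\Sigma^n}$, for $a>0$ and $b\in\bR$, with central charge $-\int e^{-(b+ia)H}\operatorname{ch}$. Skyscraper sheaves are stable of phase $1$.
\item There is a stability condition $\sigma^{a,b}_\Pi$ for which $F$ is semistable if and only if $g^*F$ is, with the same phase and central charge.
\item Let $\iota:X\hookrightarrow\bP^n$ be an embedding and put $\Phi=s^*\iota_*$. For $a$ large there is a stability condition $\sigma^{a,b}_X$ for which $E$ is semistable if and only if $\Phi E$ is, with the same phase and central charge.
\end{enumerate}
\end{theorem}

We define $\Stab^\dagger(X)$ to be the union of the connected components containing some $\sigma^{a,b}_X$.

Let $\cM$ be the Artin stack of objects of $D^b(X)$ without negative self-extensions \cite{Lie}, and let $\nu$ be its Behrend function \cite{Beh}. Under a smooth map $U\to\cM$ of relative dimension $r$, it pulls back to $(-1)^r\nu_U$. Let $\Upsilon(T)\in\bQ(q^{1/2})$ be the virtual Poincar\'e polynomial of a finite type stack with affine stabilizers. It is additive, $\Upsilon(\bA^1)=q$, and on varieties it specializes to $\chi$ at $q^{1/2}=1$. We use two further standard properties.
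\begin{enumerate}
\item[(P1)] If $\Gamma$ is an extension of a product of general linear groups by a unipotent group, then $\Upsilon([S/\Gamma])=\Upsilon(S)/\Upsilon(\Gamma)$.
\item[(P2)] Suppose $T'\to T$ is bijective on isomorphism classes of $\bC$-points and surjective on their automorphism groups, with unipotent kernels of dimension $e$. Then $\Upsilon(T')=q^{-e}\Upsilon(T)$.
\end{enumerate}
For $T\to\cM$, put $\Upsilon_\nu(T)=\sum_m m\,\Upsilon(T|_{\nu=m})$.

\begin{defn}[\cite{JS,PT}]
Suppose $Z(\gamma)\in\bR_{>0}e^{i\pi\phi}$ with $\phi\in(0,2]$. Let $\Fl_l(\gamma)$ be the stack of chains $0=E_0\subsetneq\cdots\subsetneq E_l=E$ in the abelian category $\cP(\phi)$ with $[E]=\gamma$. It maps to $\cM$ by $E$. Define
\begin{equation}\label{eqndt}
\DT_\sigma(\gamma)=\lim_{q^{1/2}\to1}(q-1)\sum_{l\geq1}\frac{(-1)^l}{l}\,\Upsilon_\nu(\Fl_l(\gamma)).
\end{equation}
If $Z(\gamma)=0$, put $\DT_\sigma(\gamma)=0$. The BPS indices are defined by $\DT_\sigma(\gamma)=\sum_{m\mid\gamma}m^{-2}\Omega_\sigma(\gamma/m)$.
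\end{defn}

The existence of this limit is Joyce's theorem on the absence of poles \cite{Joy}. Our proof recovers it, along with the constructibility and boundedness of the loci involved.

\section{Complexity of Constructible Functions}\label{seccomplexity}

This section introduces the quantity that we will track through wall-crossing.

\begin{defn}
A function $\alpha:\bA^N\to\bQ$ has \emph{complexity at most $K$} if
\[
\alpha(x)=\sum_j c_j\,\chi\big(S_j\cap(\{x\}\times\bA^{K_j})\big),\qquad \sum_j|c_j|\leq 2^K,
\]
where the sum is finite, $K_j\leq K$, and $S_j\subset\bA^N\times\bA^{K_j}$ is the zero set of polynomials of degree at most two. The complexity of a set is that of its indicator function.
\end{defn}

\begin{lemma}\label{lemcalculus}
Complexity is subadditive under products and does not increase under pullback by affine-linear maps. It increases by at most $l$ when $l$ coordinates are integrated out. It also increases by at most $l$ when we take a linear combination whose coefficients have absolute values summing to at most $2^l$.
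\end{lemma}
\begin{proof}
For products, take fiber products of the $S_j$. The other statements are immediate from the definition and Fubini's theorem.
\end{proof}

\begin{lemma}\label{lemrank}
Consider finitely many matrices depending affine-linearly on $x\in\bA^N$, with $m$ columns in total. Any subset of $\bA^N$ defined by conditions on their ranks has complexity at most $3m^2$.
\end{lemma}
\begin{proof}
First take one matrix $D(x)$, with kernel of dimension $k(x)$. A Schubert cell of the Grassmannian $\mathrm{Gr}(j,m)$ is an affine space of $m\times j$ matrices $B$, and the equation $D(x)B=0$ is quadratic. Summing the Euler characteristics of its solution sets over the $\binom mj$ cells gives $\binom{k(x)}j$. The indicator function of $\{k(x)=r\}$ is $\sum_j(-1)^{j-r}\binom jr\binom{k(x)}j$. Since $\sum_j\binom jr\binom mj\leq3^m$, it has complexity at most $2m^2$. For several matrices, multiply these functions and sum over the at most $2^m$ allowed tuples of ranks.
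\end{proof}

We also need to divide by tori. Suppose $\bT=(\bC^*)^I$ acts on $\bA^N$, scaling each coordinate by $t_a/t_b$ for some $a\neq b$ in $I$. Regard that coordinate as an edge from $a$ to $b$. The \emph{support graph} of $x$ has vertex set $I$, and its edges are the coordinates that are nonzero at $x$. For a partition $\rho$ of $I$, let $\bT_\rho\cong(\bC^*)^{|\rho|}$ consist of the elements that are constant on each block.

\begin{lemma}\label{lemslices}
For each $\rho$ there is a collection $\mathcal L_\rho$ of at most $2^N$ affine subspaces with the following property. The action maps $\bigsqcup_{L\in\mathcal L_\rho}(\bT/\bT_\rho)\times L$ bijectively onto the set of points whose support graph has connected components $\rho$.
\end{lemma}
\begin{proof}
Order the coordinates. Build a spanning forest of the support graph by taking each of its edges in turn unless it closes a cycle. The result is a given forest $\tau$ exactly when the coordinates in $\tau$ are nonzero, and every other coordinate vanishes unless its ends are joined by earlier edges of $\tau$. If $\tau$ has components $\rho$, then $\bT/\bT_\rho$ acts simply transitively on the nonzero values of the coordinates in $\tau$. So we take one $L$ for each such $\tau$, defined by these vanishing conditions and by setting the coordinates in $\tau$ equal to $1$.
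\end{proof}

\section{Bounds for Behrend Functions}\label{secbehrend}

Here we bound the integral of a function of given complexity against a Behrend function. For an irreducible $Y\subset\bA^N$, let $\Eu_Y$ be its local Euler obstruction. Let $T^*_Y\subset\bA^{2N}$ be the closure of the conormal bundle of its smooth locus.

\subsection{Degrees of Normal Cones and Conormal Varieties}

\begin{lemma}\label{lemcone}
Let $R\subset\bA^N$ be the subscheme defined by polynomials $f_1,\dots,f_r$ of degree at most two. Then $\nu_R=\sum_i c_i\Eu_{Y_i}$, where $\sum_i|c_i|\leq2^r$ and $\deg T^*_{Y_i}\leq2^{N+r}$ for each $i$.
\end{lemma}
\begin{proof}
Let $\mathfrak C_i\subset\bA^N\times\bA^r$ be the irreducible components of the normal cone of $R$. Let $m_i$ be their multiplicities and $Y_i$ their images in $\bA^N$. By definition \cite[Section 1]{Beh},
\[
\nu_R=\sum_i(-1)^{\dim Y_i}m_i\Eu_{Y_i}.
\]

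For an irreducible family of affine varieties dominating $\bA^1$, the cycle of the fiber over $0$ has degree at most that of a general fiber. Indeed, the family of projective closures is flat, and the components at infinity contribute non-negatively. We apply this twice.

First let $\mathcal V$ be the closure of the family of graphs $\mathcal V_t=\{(x,y):f(x)=ty\}$, for $t\neq0$. Its coordinate ring is the extended Rees algebra, so its fiber over $0$ is the normal cone. B\'ezout's inequality gives $\sum m_i\leq\deg\mathcal V_t\leq2^r$.

Next let $\mathcal N$ be the closure of the family of conormal bundles
\[
\mathcal N_t=\Big\{(x,y,\xi,\eta): f(x)=ty,\ \ t\xi+\sum_j\eta_j\,df_j(x)=0\Big\},\qquad t\neq0.
\]
These have dimension $N+r$ and degree at most $2^{N+r}$. Choose a divisor over $\mathfrak C_i$ in the normalization of $\mathcal V$. Near its general point there are analytic coordinates $(z,u)$ with $t=u^m$, and the divisor $\{u=0\}$ is immersed onto an open part of $\mathfrak C_i$. The nearby hypersurfaces on which $u$ is constant are then immersed onto open parts of $\mathcal V_t$. Their tangent spaces converge to those of $\mathfrak C_i$. Hence $T^*_{\mathfrak C_i}$ lies in $\mathcal N_0$, and for dimension reasons it is a component. So $\deg T^*_{\mathfrak C_i}\leq2^{N+r}$.

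Finally, on a dense open subset of $\mathfrak C_i$ the projection is a submersion to the smooth locus of $Y_i$. There a covector $(\xi,0)$ is conormal to $\mathfrak C_i$ exactly when $\xi$ is conormal to $Y_i$. So some irreducible component of $T^*_{\mathfrak C_i}\cap\{\eta=0\}$ projects dominantly to $T^*_{Y_i}$. Therefore $\deg T^*_{Y_i}\leq\deg T^*_{\mathfrak C_i}$.
\end{proof}

\subsection{Integrals over Intersections of Quadrics}

\begin{lemma}\label{lemmorse}
Let $S\subset\bA^N$ be the zero set of polynomials $g_j$ of degree at most two, and let $Y\subset\bA^N$ be irreducible. Then $\left|\int_S\Eu_Y\,d\chi\right|\leq9^N(\deg T^*_Y)^2$.
\end{lemma}
\begin{proof}
Put $\psi=\sum|g_j|^2+\varepsilon|x|^2$ and $c=\varepsilon r_0^2$. As $\varepsilon$ decreases to $0$, the compact semialgebraic sets $\{\psi\leq c\}$ decrease to $S\cap\{|x|\leq r_0\}$. Let $Y'$ be a closed complex subvariety. For $r_0$ large, $Y'\cap S$ deformation retracts onto its intersection with this ball. By semialgebraic triviality and continuity of \v Cech cohomology, it follows that $\chi(Y'\cap\{\psi\leq c\})=\chi(Y'\cap S)$ for $\varepsilon$ small. Ordinary and compactly supported Euler characteristics agree for complex varieties, and $\Eu_Y$ is a linear combination of finitely many functions $1_{Y'}$. So we can arrange that
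\[
\int_S\Eu_Y\,d\chi=\int_{\{\psi\leq c\}}\Eu_Y\,d\chi .
\]

Fix a Whitney stratification of $Y$. Increase $c$ slightly so that it is a regular value on every stratum. Then add a small generic real linear function to $\psi$, making it a stratified Morse function. Neither change affects the right-hand side. The characteristic cycle of $\Eu_Y$ is $\pm T^*_Y$, so its normal Morse index is $1$ on the open stratum and $0$ on the others. By the index theorem (\cite[Section 9.5]{KaS}, see also \cite{ST}), the integral is the sum of $(-1)^{\mathrm{index}}$ over the critical points of $\psi$ in the open stratum with $\psi<c$.

Write $\psi(x)=\widetilde\psi(x,\bar x)$ with $\widetilde\psi$ a complex polynomial of degree at most four, and let $\overline Y$ be the complex conjugate variety. A nondegenerate critical point $x$ gives a nondegenerate critical point $(x,\bar x)$ of $\widetilde\psi$ on the smooth locus of $Y\times\overline Y$. This is an isolated point of the intersection of $T^*_Y\times T^*_{\overline Y}$ with the graph of $d\widetilde\psi$. The graph is defined by $2N$ equations of degree at most three, so B\'ezout's inequality finishes the proof.
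\end{proof}

\begin{prop}\label{propbehrend}
Let $R\subset\bA^N$ be defined by $r$ polynomials of degree at most two, and let $\alpha$ have complexity at most $K$. Then
\[
\Big|\int_R\alpha\,\nu_R\,d\chi\Big|\leq36^{N+r+K}.
\]
\end{prop}
\begin{proof}
The pullback of $\Eu_{Y_i}$ to $\bA^N\times\bA^{K_j}$ is the Euler obstruction of $Y_i\times\bA^{K_j}$, whose conormal variety has the same degree as $T^*_{Y_i}$. By Fubini's theorem and Lemmas \ref{lemcone} and \ref{lemmorse}, the integral is at most $2^K2^r9^{N+K}4^{N+r}$ in absolute value.
\end{proof}

\section{Matrix Models}\label{secmodels}

To use Proposition \ref{propbehrend} we must describe objects of $D^b(X)$, and flags of them, by matrices.

\subsection{From Sheaves to Modules}

\begin{defn}
Let $G$ be a vector bundle on $X$ with an action of an algebra $A$. Put $\Psi=R\Hom(G,-):D^b(X)\to D^b(A)$. For an integer $h\geq0$, define the \emph{window}
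\[
\cE=\{E : H^i(\Psi E)=0\text{ for }|i|>h\}.
\]
We call $(A,\Psi,h)$ a \emph{model} if the following hold.
\begin{enumerate}
\item[(M1)] $\Psi$ is bijective on $\Ext^i(E,F)$ for $i\leq2$ and $E,F\in\cE$.
\item[(M2)] $\|[E]\|=O(|\Psi E|)$ for $E\in\cE$.
\item[(M3)] For all $V$ and $\gamma$, the set of $d\in\End^1(V)$ representing $\Psi E$ for some $E\in\cE$ of class $\gamma$ has complexity $O(|V|^2)$.
\end{enumerate}
\end{defn}

The window is closed under extensions. The minimal complexes of its objects lie in a fixed finite range of degrees. A tilting bundle gives a model for every $h$, by Lemma \ref{lemrank}. In general we use a version for complexes of the embedding of sheaves into modules of \cite{AK}.

\begin{prop}\label{propmodel}
Let $X\subset\bP^n$ and $h\geq0$. For $\ell$ large there is a model with $\Psi E=\bigoplus_{j=0}^\ell R\Gamma(E(j))$. Its window contains all complexes with cohomology sheaves in degrees $[-h,h-n]$.
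\end{prop}
\begin{proof}
Let $\mathsf R$ be the homogeneous coordinate ring of $X$ and take $\ell\geq n$. Let $A$ be the algebra whose modules are the graded $\mathsf R$-modules with weights in $[0,\ell]$. Its indecomposable projectives are the truncations of $\mathsf R(-j)$ for $0\leq j\leq\ell$. Take $G=\bigoplus_{j=0}^\ell\cO_X(-j)$. The left adjoint $\Lambda$ of $\Psi$ replaces the $j$th projective by $\cO_X(-j)$.

If $E$ lies in degrees $[a,b]$, then $\Psi E$ lies in degrees $[a,b+n]$. This gives the last assertion. In the other direction, Beilinson's spectral sequence for $\iota_*E(n)$ shows that
\begin{equation}\label{eqnbeilinson}
H^i(\Psi E)=0\text{ for }j\leq i\leq j+n\quad\Longrightarrow\quad\mathcal H^j(E)=0.
\end{equation}
So objects of $\cE$ lie in degrees $[-h-n,h]$.

\emph{Choice of $\ell$.} Let $\mathsf C(E)$ be the cone of the counit $\Lambda\Psi E\to E$. It is an integral functor, whose kernel $\mathcal K$ is the cone of $G^\vee\boxtimes^L_AG\to\cO_\Delta$. For $x\in X$, let $F_\bullet$ be a graded free $\mathsf R$-resolution of the homogeneous coordinate ring of $x$, with generators of non-negative weight. Its truncation resolves $\Psi\cO_x$. So $\Lambda\Psi\cO_x$ is the sheafification of the subcomplex spanned by the generators of weight at most $\ell$, and $\mathsf C(\cO_x)$ is the sheafification of the quotient complex.

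Put $m=2h+4n+4$. The generators of $F_0,\dots,F_m$ can be chosen with weights bounded independently of $x$, by resolving the flat family of these rings over each member of a finite affine cover of $X$. Choose $\ell$ above this bound. Then every $\mathsf C(\cO_x)$ lies in degrees less than $-m$, and so does $\mathcal K$ by Nakayama's lemma. Hence
\begin{equation}\label{eqncounit}
\mathsf C(E)\text{ lies in degrees less than }-h-3n-4\text{ for }E\in\cE.
\end{equation}
In particular $\Ext^i(\mathsf C(E),F)=0$ for $i\leq3$ and $E,F\in\cE$. By adjunction this proves (M1).

\emph{The image of the window.} Put $v=h+2n+1$. We claim that $P\in D^b(A)$ is isomorphic to $\Psi E$ with $E\in\cE$ if and only if
\begin{equation}\label{eqntest}
H^i(P)=0\text{ for }|i|>h\qquad\text{and}\qquad H^i(\mathrm{Cone}(P\to\Psi\Lambda P))=0\text{ for }i\geq-v.
\end{equation}
If $P=\Psi E$, then this cone is $\Psi\mathsf C(E)[-1]$, and \eqref{eqntest} follows from \eqref{eqncounit}. Conversely, \eqref{eqntest} gives $H^i(P)\cong H^i(\Psi\Lambda P)$ for $i>-v$. By \eqref{eqnbeilinson}, $\Lambda P$ has no cohomology sheaves in degrees strictly between $-v$ and $-h-n$. So there is a triangle $E'\to\Lambda P\to E$ with $E'$ in degrees at most $-v$ and $E$ in degrees at least $-h-n$. As $\Psi E'$ lies in degrees less than $-h-n$, the map $P\to\Psi E$ is an isomorphism on cohomology in degrees at least $-h-n$. Both sides vanish in lower degrees, which proves the claim.

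The same triangle shows that, for a vector bundle $F$,
\begin{equation}\label{eqnclass}
\chi(F,E)=\sum_{i\geq-h-n}(-1)^i\dim\Ext^i(F,\Lambda P).
\end{equation}
Finitely many $F$ determine $[E]$ in this way. Both $R\Hom(F,\Lambda P)$ and the cone in \eqref{eqntest} have the form $P\otimes_AT$, with $T$ a fixed bounded complex of finite dimensional modules. For $P=(V,d)$, these are complexes of dimension $O(|V|)$ whose differentials are affine-linear in $d$. So \eqref{eqnclass} gives (M2), and Lemma \ref{lemrank} gives (M3).
\end{proof}

Fix a model for the rest of this section.

\begin{lemma}\label{lemchart}
Suppose $d\in\Com(W)$ represents $\Psi E$, where $E\in\cE$ has no negative self-extensions. Then $\nu(E)=\pm\nu_{\Com(W)}(d)$, with a sign depending only on $W$.
\end{lemma}
\begin{proof}
Let $\cM_A$ be the Artin stack of objects of $D^b(A)$ without negative self-extensions \cite{TV}. The window is open in families. By (M1), $\Psi$ identifies infinitesimal automorphisms, deformations and obstructions, so it is \'etale from $\cM\cap\cE$ to $\cM_A$.

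Over an Artin local ring, a complex of projectives is the sum of a contractible complex and one that is minimal at the closed point. Hence any further deformation of the object is realized by deforming the differential on $W$. So $\Com(W)\to\cM_A$ is smooth near $d$. Its relative dimension is $\dim\End^0(W)$ minus the dimension of the space of null-homotopic maps. Since $\End^*(W)$ is exact in negative degrees, this equals $\sum_{i\leq0}(-1)^i\dim\End^i(W)$.
\end{proof}

\subsection{Flags}\label{subsecflags}

Let $\cB=\cP(J)\subset\cE$ for some stability condition and some interval $J$ of length less than $1$, possibly a point. Assume that there is a homomorphism $\lambda:\Knum(X)\to\bR$ with
\begin{equation}\label{eqnlambda}
|\Psi E|\leq\lambda(E)\quad\text{for }E\in\cB.
\end{equation}
By (M1) we may identify $\cB$ with its image in $D^b(A)$. This image is closed under extensions and summands, and has no negative Ext groups. A \emph{$k$-flag} is a chain $0=E_0\subset\cdots\subset E_k=E$, in a heart containing $\cB$, whose factors lie in $\cB$. Zero factors are allowed.

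Let $W_j$ be the graded module underlying the minimal complex of $E_j/E_{j-1}$. The \emph{type} of the flag is the vector $\bw=(w_c)$ of multiplicities, where $c$ runs over triples consisting of a step $j$, a degree and an indecomposable projective. There are $O(k)$ such triples. Write $|\bw|=\sum w_c$ and $\bw!=\prod w_c!$. By \eqref{eqnlambda}, $|\bw|\leq\lambda(E)$.

For a type $\bw$, put $W=\bigoplus W_j$ and fix a decomposition of the $W_j$ into indecomposables, indexed in total by a set $I_\bw$. Let $\End^*_F(W)$ consist of the maps preserving every $W_{\leq j}$. Let $\Gamma_\bw$ be the group of units of $\End_F^0(W)$. It is an extension of $\prod GL_{w_c}$ by a unipotent group, and it has maximal torus $\bT=(\bC^*)^{I_\bw}$. Let $S_\bw\subset\End_F^1(W)$ be the set of differentials whose diagonal blocks $d_j$ are minimal and lie in $\cB$. Each $d\in S_\bw$ defines a flag.

\begin{lemma}\label{lemflags}
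Every flag of type $\bw$ is isomorphic to the flag of some $d\in S_\bw$. Every isomorphism between two such flags is induced by an element of $\Gamma_\bw$. The elements fixing $d$ and inducing the identity form a unipotent group of dimension
\[
e(\bw)=\sum_{i<0}(-1)^{i+1}\dim\End^i_F(W).
\]
\end{lemma}
\begin{proof}
Suppose $E_{j-1}$ is represented by a differential on $W_{\leq j-1}$. The extension class of $E_j$ is represented by a closed map $W_j\to W_{\leq j-1}$ of degree one, and this completes a differential on $W_{\leq j}$. This proves the first statement by induction.

Let $u:(W,d)\to(W,d')$ be a chain map inducing an isomorphism of flags, and suppose it preserves $W_{\leq i}$ for $i<j$. The composite $W_{\leq j}\to W/W_{\leq j}$ is null-homotopic and factors through $W_j$. Since $\Ext^{-1}(W_{\leq j-1},W/W_{\leq j})=0$, the map $W_j\to W/W_{\leq j}$ is itself null-homotopic. Lift a homotopy to $W$ and extend it by zero on the other summands. It changes $u$ into a map preserving $W_{\leq j}$, without changing it on $W_{\leq j-1}$. So we may assume that $u$ is filtered. Its diagonal blocks are then homotopy equivalences of minimal complexes, hence invertible, and $u\in\Gamma_\bw$.

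The complexes $\End_F^*(W)$ and $\End^*(W)/\End_F^*(W)$ are iterated extensions of complexes $\Hom^*(W_i,W_j)$. So they are exact in negative degrees. Exactness of the second shows that a filtered null-homotopic map has a filtered null-homotopy. Hence the group in the last statement is $1+[d,\End_F^{-1}(W)]$. It is unipotent because the $d_j$ are minimal. Exactness of the first complex gives its dimension.
\end{proof}

Let $\alpha$ be a function on the isomorphism classes of $\cB$. We regard it as a function on each $\End^1(V)$, which is zero unless $(V,d)$ is a complex lying in $\cB$. For constructible $\alpha_1,\dots,\alpha_k$, the \emph{Hall product} is
\[
(\alpha_1*\cdots*\alpha_k)(E)=\int_{k\text{-flags of }E}\ \prod_j\alpha_j(E_j/E_{j-1})\,d\chi .
\]
By Lemma \ref{lemflags}, the relevant flags form a constructible set: it is a quotient of the set of pairs $(d,u)$ with $d\in S_\bw$ and $u:(W,d)\to E$ a quasi-isomorphism. Forgetting steps of a flag is a constructible map, since its graph is described by the existence of chain maps and homotopies. So $*$ is associative by Fubini's theorem.

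\begin{lemma}\label{lemhall}
Suppose $\alpha_j$ is supported on objects of class $\gamma_j$ and has complexity at most $c|W|^2$ on every $\End^1(W)$. If $k$, $|V|$ and $\sum\lambda(\gamma_j)$ are at most $M$, then $\alpha_1*\cdots*\alpha_k$ has complexity $O(M^2)$ on $\End^1(V)$. The implied constant depends only on $c$ and the model.
\end{lemma}
\begin{proof}
Only types with $|\bw|\leq M$ contribute, and there are $2^{O(M)}$ of them. Fix one, and fix $E=(V,d_V)$. Let $U$ be the set of pairs $(d,u)$ as above, and let $\overline U$ be its quotient by homotopies of $u$. The fibers of $U\to\overline U$ are affine spaces. By Lemma \ref{lemflags}, the fiber of $\overline U$ over a flag is $\Gamma_\bw/N$ for a unipotent subgroup $N$. So $\bT$ acts freely on $\overline U$ and on $U$. Moreover
\[
\chi(\bT\backslash\Gamma_\bw/N)=\chi(\bT\backslash\Gamma_\bw)=\bw! .
\]
The contribution of the type $\bw$ is therefore $\frac1{\bw!}\int_{U/\bT}\prod\alpha_j(d_j)\,d\chi$.

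Give $\End_F^1(W)\times\Hom^0(W,V)$ coordinates adapted to $I_\bw$. Add to $I_\bw$ one more vertex, representing $V$, so that the coordinates of $u$ are edges ending there. Freeness means that all points of $U$ have connected support graph. By Lemma \ref{lemslices}, the integral over $U/\bT$ is a sum of $2^{O(M^2)}$ integrals over affine subspaces that do not depend on $d_V$.

As a function of $(d_V,d,u)$, the integrand is a product of the following factors. The $d_j$ must be minimal and the differential of the cone of $u$ must square to zero; these conditions have complexity $0$. The cone must be acyclic, which has complexity $O(M^2)$ by Lemma \ref{lemrank}. Finally, $\prod\alpha_j(d_j)$ has complexity at most $c\sum|W_j|^2\leq cM^2$. Now apply Lemma \ref{lemcalculus}.
\end{proof}

\section{Bounds for Semistable Loci}\label{secsemistable}

We now show that semistability has quadratic complexity. Write $\delta_{\gamma,\phi}$ for the indicator function of the objects of class $\gamma$ in $\cP(\phi)$.

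\begin{defn}
Fix a model and a bounded open interval $J$. We say that $\sigma$ is \emph{controlled on $J$}, with constant $c$, if $\cP(J)\subset\cE$ and the following hold for all $\phi\in J$.
\begin{enumerate}
\item[(a)] $|\Psi E|\leq c|Z(E)|$ for $E\in\cP(\phi)$.
\item[(b)] $\delta_{\gamma,\phi}$ has complexity at most $c|V|^2$ on $\End^1(V)$, for all $\gamma$ and $V$.
\end{enumerate}
\end{defn}

\subsection{Deforming the Stability Condition}

\begin{prop}\label{propdeform}
Put $\varepsilon=1/10$. Suppose $\sigma$ is controlled on $(a-\varepsilon,b+\varepsilon)$. Then every $\sigma'=(Z',\cP')$ at distance less than $\varepsilon$ from $\sigma$ is controlled on $(a,b)$, with a constant independent of $\sigma'$.
\end{prop}
\begin{proof}
We have $\cP'((a,b))\subset\cP((a-\varepsilon,b+\varepsilon))\subset\cE$. Fix $\phi\in(a,b)$ and put
\[
\cB=\cP((\phi-\varepsilon,\phi+\varepsilon)),\qquad\lambda=2c\operatorname{Re}(e^{-i\pi\phi}Z).
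\]
Then $\cP'(\phi)\subset\cB$. Applying (a) to Harder--Narasimhan factors gives
\[
|\Psi E|\leq c\,m_\sigma(E)\leq\lambda(E)\leq2c\,m_\sigma(E)\leq2ce^\varepsilon m_{\sigma'}(E)\quad\text{for }E\in\cB.
\]
This proves \eqref{eqnlambda}, and also (a) for $\sigma'$. Let $\Delta$ be the set of classes of nonzero objects of $\cB$. We have $\lambda\geq1$ on $\Delta$, and $\|\gamma\|=O(\lambda(\gamma))$ by (M2). So each class has finitely many decompositions into elements of $\Delta$.

Define
\[
\cB^+=\cB\cap\cP'(>\phi),\qquad\cB^0=\cP'(\phi),\qquad\cB^-=\cB\cap\cP'(<\phi).
\]
Every $E\in\cB$ has a unique $3$-flag with factors $E^+,E^0,E^-$ in these categories, obtained by grouping its $\sigma'$-Harder--Narasimhan factors. We only need to check that $E^\pm\in\cB$. The $\sigma$-phases of $E^+$ exceed $\phi-\varepsilon$. Those of the cone $Q$ of $E^+\to E$ are less than $\phi+\varepsilon$. The triangle $Q[-1]\to E^+\to E$ then shows that $E^+\in\cB$. The argument for $E^-$ is symmetric.

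For $\gamma\in\Delta$, let $\operatorname{sgn}\gamma\in\{+,0,-\}$ be the sign of $\operatorname{Im}(e^{-i\pi\phi}Z'(\gamma))$. The $\sigma'$-phases in $\cB$ are within $2\varepsilon$ of $\phi$, so nonzero objects of $\cB^+$, $\cB^0$ and $\cB^-$ have the corresponding signs. Let $\mathbf 1_\gamma$ and $\theta_\gamma$ be the indicator functions of the objects of class $\gamma$ in $\cB$ and in $\cB^{\operatorname{sgn}\gamma}$. Uniqueness of filtrations gives
\begin{align}
\mathbf 1_\gamma&=\sum\delta_{\gamma_1,\phi_1}*\cdots*\delta_{\gamma_k,\phi_k},\label{eqnhn1}\\
\theta_\gamma&=\mathbf 1_\gamma-\sum_{k=2,3}\ \sum\theta_{\gamma_1}*\cdots*\theta_{\gamma_k}.\label{eqnhn2}
\end{align}
The sums are over decompositions of $\gamma$ in $\Delta$. In \eqref{eqnhn1}, $\phi_j\in(\phi-\varepsilon,\phi+\varepsilon)$ is the phase of $Z(\gamma_j)$, and these strictly decrease. In \eqref{eqnhn2} the signs strictly decrease. By induction on $\lambda$, all these functions are constructible.

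Iterate \eqref{eqnhn2} until only the functions $\mathbf 1_{\gamma_j}$ remain. A given product of $k$ of them occurs at most once for each planar rooted tree with $k$ leaves and no unary vertices. So its coefficient is at most $16^k$ in absolute value. Substituting \eqref{eqnhn1}, we obtain
\begin{equation}\label{eqnwall}
\theta_\gamma=\sum_{\gamma_1+\cdots+\gamma_k=\gamma}n(\gamma_1,\dots,\gamma_k)\,\delta_{\gamma_1,\phi_1}*\cdots*\delta_{\gamma_k,\phi_k},\qquad|n(\gamma_1,\dots,\gamma_k)|\leq32^k.
\end{equation}

We can now prove (b) for $\sigma'$. The case $\gamma=0$ follows from Lemma \ref{lemrank}. Otherwise we may suppose that $\delta'_{\gamma,\phi}$ is not identically zero on $\End^1(V)$. Then it equals $\theta_\gamma$, and $\lambda(\gamma)=O(\|\gamma\|)=O(|V|)$ by (M2). Put $M=\max(\lambda(\gamma),|V|)$. In \eqref{eqnwall} we have $k\leq M$ and $\|\gamma_j\|=O(M)$, so there are $(2M)^{O(M)}$ terms. Each Hall product has complexity $O(M^2)$ by Lemma \ref{lemhall}. Hence so does $\theta_\gamma$. None of the constants depends on $\sigma'$ or $\phi$.
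\end{proof}

Two points in one connected component of a metric space are joined by a finite chain with steps shorter than $\varepsilon$. So Proposition \ref{propdeform} carries control across a component, provided that we start with a long enough interval.

\subsection{Products of Projective Lines}

Let $(A_\Pi,\Psi_\Pi)$ come from the tilting bundle $(\cO\oplus\cO(1))^{\boxtimes n}$ on $\Pi$. The first part of the next proof is the algebraicity result of \cite[Section 5]{LLL}; we include the argument.

\begin{lemma}\label{lemproduct}
For every $(a,b)$ and every bounded open interval $J$, the stability condition $\sigma^{a,b}_\Pi$ is controlled on $J$ once $h$ is large.
\end{lemma}
\begin{proof}
Line bundles on an abelian variety are stable for every numerical stability condition \cite[Section 2]{FLZ}. The central charge of $L=g^*\cO(k_1,\dots,k_n)$ is $-\prod_j(2k_j-b-ia)$. So its phase is
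\[
1+\frac1\pi\sum_j\arg(2k_j-b-ia)+2m,
\]
with arguments in $(-\pi,0)$ and an integer $m$ independent of $(a,b)$. The nonzero maps $L\to\cO_x\to L[n]$ put this phase in $[1-n,1]$. Letting $b\to\pm\infty$ shows that $m=0$.

The simple $A_\Pi$-modules correspond to the objects $\cO(k_1,\dots,k_n)[-\sum k_j]$ with $k_j\in\{0,-1\}$. For $b=-1$ these are semistable, and their phases and masses tend to $1$ as $a\to0$. For small $a$, the heart $\cP((1/2,3/2])$ therefore contains the category of $A_\Pi$-modules, and so equals it. It follows that $\sigma_\Pi^{a,-1}$ converges as $a\to0$ to the stability condition $\tau$ in which every module has phase $1$ and central charge minus its dimension. The family $\sigma_\Pi^{a,b}$ is continuous, since $g^*$ preserves Harder--Narasimhan filtrations and masses. So it lies in the component of $\tau$.

A complex is $\tau$-semistable exactly when its cohomology lies in one degree. By Lemma \ref{lemrank}, $\tau$ is controlled on any given bounded interval for $h$ large. Now apply Proposition \ref{propdeform} along a chain.
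\end{proof}

\subsection{General Projective Varieties}

\begin{prop}\label{propcontrolled}
Let $\sigma\in\Stab^\dagger(X)$ and let $J$ be a bounded open interval. There is a model in which all stability conditions near $\sigma$ are controlled on $J$ with the same constant.
\end{prop}
\begin{proof}
By Proposition \ref{propdeform}, it is enough to show that each $\sigma_X^{a,b}$ is controlled on any given bounded open interval $J'$ in some model. By Lemma \ref{lemproduct}, $\sigma_\Pi^{a,b}$ is controlled on $J'$. In particular, its objects with phases in $J'$ have cohomology sheaves in a bounded range of degrees. The functor $\Phi=s^*\iota_*$ is exact and faithful on coherent sheaves, so the same is true on $X$. Choose a model as in Proposition \ref{propmodel} whose window contains $\cP(J')$.

The sheaf $\cO_{\bP^n}$ is a summand of $s_*\cO_\Pi$. So for $E\in\cP(\phi)$ with $\phi\in J'$,
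\[
|\Psi E|=O\Big(\sum_{j=0}^\ell\dim H^*(\Pi,\Phi E\otimes s^*\cO(j))\Big)=O(|\Psi_\Pi\Phi E|)=O(|Z(E)|).
\]
This is (a).

The part of $\Psi E$ with weights $0,\dots,n$ is the image of $\iota_*E$ under Beilinson's equivalence. Hence $\Psi_\Pi\Phi E\cong\Psi E\otimes_AT$ for a fixed bounded complex $T$ of finite dimensional bimodules, which we may take to be projective. The assignment $(V,d)\mapsto(V,d)\otimes_AT$ is affine-linear in $d$, and $|V\otimes_AT|=O(|V|)$. By Theorem \ref{thmli}, $\delta_{\gamma,\phi}$ is the product of the indicator function in (M3) with the pullback of $\delta_{\Phi\gamma,\phi}$ along this map. So (b) follows from Lemma \ref{lemcalculus}.
\end{proof}

\section{A Cluster Expansion for Donaldson--Thomas Invariants}\label{seccluster}

The aim of this section is to write \eqref{eqndt} as a finite sum of Euler characteristics with bounded coefficients. We take a logarithm with respect to direct sum, as in \cite{BR}, and apply Mayer's expansion in connected graphs. Related sums over graphs appear for quivers in \cite{MR}.

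Let $\sigma$ be controlled, with constant $c$, on an interval containing $\phi$. We use Section \ref{subsecflags} with $\cB=\cP(\phi)$ and $\lambda=c\operatorname{Re}(e^{-i\pi\phi}Z)$. Put $[m]=(q^m-1)/(q-1)$ and $[m]!=[1]\cdots[m]$. Since $\Upsilon(GL_m)=q^{\binom m2}(q-1)^m[m]!$, we have
\begin{equation}\label{eqnomega}
\frac{q^{e(\bw)}}{\Upsilon(\Gamma_\bw)}=\frac{\omega(\bw)}{\bw!\,(q-1)^{|\bw|}},\qquad\omega(\bw)=q^{Q(\bw)}\frac{\bw!}{\prod[w_c]!}.
\end{equation}
Here $Q(\bw)=e(\bw)-\dim\Gamma_\bw+\sum\binom{w_c+1}2$. This is a polynomial of degree at most two in $\bw$, with $Q(0)=0$ and $Q(\bw)=O(|\bw|^2)$.

For $B\subset I_\bw$, let $\omega(B)$ be the value of $\omega$ on the type of $B$. For a partition $\rho$ of $I_\bw$, define
\[
\kappa_\rho=\sum_{\pi\geq\rho}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\omega(B),
\]
where $\pi$ runs over the partitions refined by $\rho$.

\begin{lemma}\label{lemcumulant}
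The limit $\bar\kappa_\rho=\lim_{q\to1}\kappa_\rho/(q-1)^{|\rho|-1}$ exists. If $1\leq|\bw|\leq M$, then $|\bar\kappa_\rho|\leq(2M)^{O(M)}$.
\end{lemma}
\begin{proof}
Put $q=e^\hbar$. If $\log((e^z-1)/z)=\sum a_lz^l$, then $\log([j]/j)=\sum a_l(j^l-1)\hbar^l$. So the coefficient of $\hbar^l$ in $\log\omega(\bw)$ is a polynomial of degree at most $l+1$ in $\bw$, vanishing at $\bw=0$.

For a set $D$ of blocks of $\rho$, let $\omega_D$ be the value of $\omega$ on their union. Define $g_D$ by $\log\omega_D=\sum_{\emptyset\neq D'\subset D}g_{D'}$. Then $g_D$ is an iterated difference of $\log\omega$ of order $|D|$, so it is divisible by $\hbar^{|D|-1}$. The same holds for $u_D=e^{g_D}-1$.

Expanding $\omega_D=\prod_{D'}(1+u_{D'})$ gives a sum over hypergraphs with vertex set $D$, each weighted by the product of $u_{D'}$ over its edges. By M\"obius inversion in the lattice of partitions, $\kappa_\rho$ is the same sum over the connected hypergraphs on the set of all blocks. A connected hypergraph satisfies $\sum(|D'|-1)\geq|\rho|-1$. So $\kappa_\rho$ is divisible by $\hbar^{|\rho|-1}$.

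For $|z|\leq1$ we have $|(e^z-1)/z-1|\leq3/4$. So on the disc $|\hbar|\leq1/M$ we have $|j/[j]|\leq7$ for $j\leq M$. Hence each product $\prod\omega(B)$ is holomorphic there and is at most $2^{O(M)}$ in absolute value. Also $\sum_\pi(|\pi|-1)!\leq M^M$. Cauchy's estimate for the coefficient of $\hbar^{|\rho|-1}$ now gives the bound.
\end{proof}

Let $S_{\bw,\gamma}\subset S_\bw$ consist of the differentials whose total object has class $\gamma$. Let $\mathcal L_\rho$ be the collections given by Lemma \ref{lemslices} for the action of $\bT$ on $\End^1_F(W)$.

\begin{prop}\label{propcluster}
Let $\gamma$ be the class of a nonzero object of $\cP(\phi)$, and put $M=\lfloor c|Z(\gamma)|\rfloor\geq1$. Then the limit \eqref{eqndt} exists, and
\begin{equation}\label{eqncluster}
\DT_\sigma(\gamma)=\sum_{k=1}^M\frac{(-1)^k}k\binom Mk\sum_\bw\frac1{\bw!}\sum_\rho\bar\kappa_\rho\sum_{L\in\mathcal L_\rho}\int_{L\cap S_{\bw,\gamma}}\nu\,d\chi .
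\end{equation}
Here $\bw$ runs over the types of $k$-flags with $1\leq|\bw|\leq M$, and $\rho$ runs over the partitions of $I_\bw$.
\end{prop}
\begin{proof}
For $\beta\neq0$, let $\cF_k(\beta)$ be the stack of $k$-flags in $\cP(\phi)$ of total class $\beta$. It is the disjoint union over $l\geq1$ of $\binom kl$ copies of $\Fl_l(\beta)$. Define
\[
p(k)=\sum_{r\geq1}\frac{(-1)^{r-1}}r\sum_{\beta_1+\cdots+\beta_r=\gamma}\Upsilon_\nu\big(\cF_k(\beta_1)\times\cdots\times\cF_k(\beta_r)\big),
\]
where each product maps to $\cM$ by direct sum. A point of such a product has at most $M$ nonzero factors in total, by \eqref{eqnlambda}. So $p$ is a polynomial in $k$ of degree at most $M$, and its $r$th term is divisible by $k^r$. The linear coefficient of $\binom kl$ is $(-1)^{l-1}/l$. Therefore
\begin{equation}\label{eqninterpolate}
\sum_{l\geq1}\frac{(-1)^l}l\Upsilon_\nu(\Fl_l(\gamma))=-p'(0)=\sum_{k=1}^M\frac{(-1)^k}k\binom Mkp(k),
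\end{equation}
where the second equality is Lagrange interpolation at $0,\dots,M$.

Now fix $k$. By Lemma \ref{lemflags}, (P1) and (P2), the part of the product with types $\bw_1,\dots,\bw_r$ contributes
\[
\Upsilon_\nu\Big(\prod_aS_{\bw_a,\beta_a}\Big)\prod_a\frac{q^{e(\bw_a)}}{\Upsilon(\Gamma_{\bw_a})}.
\]
Put $\bw=\sum\bw_a$. There are $\bw!/\prod\bw_a!$ ordered partitions of $I_\bw$ with blocks of types $\bw_1,\dots,\bw_r$. Since $\cP(\phi)$ is closed under sums and summands, each of them identifies $\prod S_{\bw_a}$ with the block diagonal elements of $S_\bw$. Write $S^\pi_{\bw,\gamma}$ for the elements of $S_{\bw,\gamma}$ that are block diagonal for an unordered partition $\pi$. Using \eqref{eqnomega}, we get
\[
p(k)=\sum_\bw\frac1{\bw!\,(q-1)^{|\bw|}}\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\,\Upsilon_\nu(S^\pi_{\bw,\gamma})\prod_{B\in\pi}\omega(B).
\]

A differential is block diagonal for $\pi$ exactly when the partition $\rho$ into components of its support graph refines $\pi$. Both $S_{\bw,\gamma}$ and $\nu$ are $\bT$-invariant. So Lemma \ref{lemslices} gives
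\[
\Upsilon_\nu(S^\pi_{\bw,\gamma})=\sum_{\rho\leq\pi}(q-1)^{|\bw|-|\rho|}\sum_{L\in\mathcal L_\rho}\Upsilon_\nu(L\cap S_{\bw,\gamma}).
\]
Exchanging the sums over $\pi$ and $\rho$, we find
\[
(q-1)p(k)=\sum_\bw\frac1{\bw!}\sum_\rho\frac{\kappa_\rho}{(q-1)^{|\rho|-1}}\sum_{L\in\mathcal L_\rho}\Upsilon_\nu(L\cap S_{\bw,\gamma}).
\]
By Lemma \ref{lemcumulant}, every term has a limit at $q^{1/2}=1$. Substituting into \eqref{eqninterpolate} gives \eqref{eqncluster}.
\end{proof}

\begin{remark}
As a check, run the same computation for two dimensional vector spaces, with $A=\bC$ and $M=2$. Then $(q-1)p(1)\to-3/4$ and $(q-1)p(2)\to-5/2$. The formula gives $2\cdot\frac34-\frac12\cdot\frac52=\frac14$, which is the usual invariant of twice a spherical object.
\end{remark}

\section{Main Argument}\label{secmain}

It remains to estimate the terms of \eqref{eqncluster}. We restate Theorem \ref{thmmain} in the generality in which it is proved.

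\begin{theorem*}
Let $X$ be a smooth projective variety and let $\sigma_0\in\Stab^\dagger(X)$. There are a constant $C$ and a neighborhood of $\sigma_0$ with the following property. For every $\sigma=(Z,\cP)$ in this neighborhood and every $\gamma\neq0$, the numbers $\DT_\sigma(\gamma)$ and $\Omega_\sigma(\gamma)$ have absolute value at most $\exp(C|Z(\gamma)|^2)$, and they vanish unless $\|\gamma\|\leq C|Z(\gamma)|$.
\end{theorem*}
\begin{proof}
By Proposition \ref{propcontrolled}, there is a model in which all $\sigma$ near $\sigma_0$ are controlled on $(-1,3)$ with one constant $c$. All implied constants below depend only on $c$ and this model.

We may assume that $\gamma$ is the class of a nonzero object $E\in\cP(\phi)$ with $\phi\in(0,2]$, since otherwise $\DT_\sigma(\gamma)=0$. Then $1\leq|\Psi E|\leq c|Z(\gamma)|$, and (M2) gives $\|\gamma\|=O(|Z(\gamma)|)$. Put $M=\lfloor c|Z(\gamma)|\rfloor$.

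Consider one integral in \eqref{eqncluster}. The indicator function of $L\cap S_{\bw,\gamma}$ on $\End^1(W)$ is the product of two functions. The first imposes the linear and quadratic conditions that $d$ is filtered, lies in $L$, has minimal diagonal blocks and squares to zero. It has complexity $0$. The second is
\[
\sum_{\gamma_1+\cdots+\gamma_k=\gamma}\ \prod_{j=1}^k\delta_{\gamma_j,\phi}(d_j).
\]
By (M2), only classes with $\|\gamma_j\|=O(M)$ contribute, so this sum has $(2M)^{O(M)}$ terms. Each term has complexity at most $c\sum|W_j|^2\leq cM^2$. So $L\cap S_{\bw,\gamma}$ has complexity $O(M^2)$. By Lemma \ref{lemchart}, $\nu$ agrees on this set with $\nu_{\Com(W)}$ up to a constant sign. Proposition \ref{propbehrend}, applied to $R=\Com(W)$, now gives
\[
\Big|\int_{L\cap S_{\bw,\gamma}}\nu\,d\chi\Big|\leq2^{O(M^2)}.
\]

The binomial coefficients in \eqref{eqncluster} sum to less than $2^M$. For each $k$ there are $2^{O(M)}$ types. For each type there are at most $M^M$ partitions, and for each partition there are $2^{O(M^2)}$ subspaces $L$. By Lemma \ref{lemcumulant}, $|\bar\kappa_\rho|\leq(2M)^{O(M)}$. Hence
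\[
|\DT_\sigma(\gamma)|\leq2^{O(M^2)}\leq\exp\big(C|Z(\gamma)|^2\big)
\]
for a suitable $C$.

Finally, $\Omega_\sigma(\gamma)=\sum_{m\mid\gamma}\mu(m)m^{-2}\DT_\sigma(\gamma/m)$, where $\mu$ is the M\"obius function. So $|\Omega_\sigma(\gamma)|\leq2\exp(C|Z(\gamma)|^2)$. If $\Omega_\sigma(\gamma)\neq0$, then some $\gamma/m$ is the class of a nonzero semistable object. Hence $\|\gamma\|=O(|Z(\gamma)|)$ and $|Z(\gamma)|\geq1/c$. The last inequality lets us absorb the factor $2$ by increasing $C$.
\end{proof}

\end{document}
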